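\documentclass[12pt,reqno]{amsproc}
\usepackage{amsfonts,amsmath,amssymb}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{introA}{Theorem \ref{main}}
\newtheorem*{introB}{Theorem \ref{det}}
\newtheorem*{introC}{Theorem \ref{Lp}}
\newtheorem*{introD}{Corollary \ref{groups}}
\newtheorem*{introE}{Theorem \ref{strong}}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathbb T}
\newcommand{\re}{\operatorname{Re}}

\begin{document}
\title[Hardy's inequality]{The best constant in the generalized Hardy
inequality and the Littlewood problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 42A05, 46L52; Secondary 30H10}
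\keywords{Hardy's inequality, Littlewood problem, maximal subdiagonal
algebra, outer function, Fuglede-Kadison determinant, left-orderable group}

\begin{abstract}
In 1981, McGehee, Pigno and Smith proved Littlewood's conjecture by showing
that Hardy's inequality remains true, with a larger constant, for an
arbitrary increasing sequence of frequencies. We show that the best constant
in their inequality is Hardy's own constant $\pi$. Hence every sum of $N$
distinct characters of the circle has $L^1$-norm at least
$\frac1\pi\log(2N+1)$. Our proof works in any finite maximal subdiagonal
algebra, and therefore on every left-orderable group. We also obtain the
conjectured optimal Littlewood constant $4/\pi^2$ for a large class of sets,
including all sets of positive density in an interval. The main tools are an
analytic cut-off of the kind used in the non-commutative Beurling theorem and
a sharp lower bound for a Fuglede-Kadison determinant.
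\end{abstract}
\maketitle

\section{Introduction}

Let $\mu$ be normalized arc length on the circle $\T$, and let $H^1$ be the
usual Hardy space. Hardy's inequality (see \cite{Du}) says that {\em if
$f=\sum_{k\ge1}a_kz^{k-1}$ belongs to $H^1$, then
$\sum_{k\ge1}|a_k|/k\le\pi\|f\|_1$.} The constant $\pi$ cannot be lowered.

In 1948, Hardy and Littlewood \cite{HL} asked whether
\begin{equation}\label{LC}
\|z^{n_1}+\cdots+z^{n_N}\|_1\ge c\log N
\end{equation}
for all integers $n_1<\cdots<n_N$, with an absolute constant $c>0$. This was
proved by Konyagin \cite{Ko} and, independently, by McGehee, Pigno and Smith
\cite{MPS}, who deduced it from the following generalized Hardy inequality.
{\em There is an absolute constant $C$ such that
\begin{equation}\label{GH}
\sum_{k=1}^N\frac{|a_k|}{k}\le C\,\Big\|\sum_{k=1}^Na_kz^{n_k}\Big\|_1
\end{equation}
for all integers $n_1<\cdots<n_N$ and all complex $a_1,\dots,a_N$.} Their
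proof gives $C=30$. See \cite{Kl} for a version with square means and
\cite{HuL} for real frequencies.

The best constants in (\ref{LC}) and (\ref{GH}) have remained unknown. For
(\ref{GH}), the question is whether gaps between the frequencies force $C$ to
be larger than $\pi$. For (\ref{LC}), the strong Littlewood conjecture
predicts that arithmetic progressions are extremal, so that
$c=4/\pi^2-o(1)$, where $4/\pi^2=0.405\ldots$. Stegeman \cite{St} and Yabuta
\cite{Ya} refined the method of \cite{MPS} and reached $c\approx0.129$. The
best bound known to us is $c\approx0.17$, due to Bloom and Green \cite{BG}.

Our approach comes from non-commutative function theory. Arveson \cite{Arv}
introduced finite maximal subdiagonal algebras $H^\infty$ inside a finite von
Neumann algebra $(\M,\tau)$. Blecher and Labuschagne \cite{BL} described the
$H^\infty$-invariant subspaces of $L^p(\M,\tau)$, and Chen, Hadwin and Shen
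\cite{CHS} extended their theorem to unitarily invariant norms. The central
device of \cite{CHS}, which builds on Saito \cite{Sai}, is an analytic
cut-off. Given $f$, one factors the contraction $\min(1,|f|^{-1})$ as
$\phi u$, with $\phi\in H^\infty$ outer and $u$ unitary. Then $f\phi$ is
bounded, and it lies in every right invariant subspace that contains $f$.

We apply this device at every height $t>0$, to the contraction
$(1+|f|^2/t^2)^{-1/2}$, and we compute what it costs. The cut-off makes
$f\phi$ small, yet multiplication by $\phi$ only moves coefficients forward.
So $\phi$ has to stay away from $I$, and this forces $f$ to be large. Outer
functions also appear in \cite{MPS}, where they damp the successive blocks of
a test function. Here they are built from $f$ itself, and nothing is lost.

We call unitaries $u_1,\dots,u_N$ in $\M$ a {\em chain} if
$u_j^*u_k\in H_0^\infty$ whenever $j<k$. The model is $u_k=z^{n_k}$. Our main
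result shows that the best constant in (\ref{GH}) is $\pi$.

\begin{introA}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, and let
$u_1,\dots,u_N$ be a chain. Then, for all $a_1,\dots,a_N\in\mathbb C$,
\[
\sum_{k=1}^N\frac{|a_k|}{k-\frac12}\le\pi\,\Big\|\sum_{k=1}^Na_ku_k\Big\|_1 .
\]
In particular, (\ref{GH}) holds with $C=\pi$, and with no smaller constant.
\end{introA}

The proof rests on a determinant inequality and on the $L^p$-inequality
obtained by integrating it. Both become equalities for the functions
$(1-rz)^{-1}$, $0\le r<1$. For $f=\sum_ka_ku_k$ and $0<x<1$, put
\[
T_f(x)=\Big(\frac1{1-x}\sum_{k=1}^N|a_k|^2x^k\Big)^{1/2},
\]
and let $\Delta$ denote the Fuglede-Kadison determinant.

\begin{introB}
Let $u_1,\dots,u_N$ be a chain, let $f=\sum_ka_ku_k\ne0$, and let $0<x<1$. If
$t=T_f(x)$, then $\Delta(I+t^{-2}f^*f)\ge1/x$.
\end{introB}

\begin{introC}
Let $u_1,\dots,u_N$ be a chain, let $f=\sum_ka_ku_k$, and let $0<p<2$. Then
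\[
\|f\|_p^p\ge\frac{\sin(\pi p/2)}{\pi}\int_0^1T_f(x)^p\,\frac{dx}x .
\]
\end{introC}

We give two applications to the Littlewood problem. The first yields
(\ref{LC}) with $c=1/\pi=0.318\ldots$, and it does so on every left-orderable
group, for instance on free groups and braid groups.

\begin{introD}
Let $G$ be a left-orderable group with left regular representation $\lambda$.
If $g_1,\dots,g_N\in G$ are distinct and $|a_k|\ge1$ for all $k$, then
\[
\Big\|\sum_{k=1}^Na_k\lambda(g_k)\Big\|_1\ge\frac1\pi\log(2N+1).
\]
\end{introD}

The second uses both ends of the spectrum and gains the remaining factor
$4/\pi$, unless the middle third of the frequencies is extremely crowded.

\begin{introE}
Let $N\ge3$, let $n_1<\cdots<n_N$ be integers, and let $|a_k|=1$ for all $k$.
Put $K=\lfloor N/3\rfloor$ and $\rho=(n_N-n_1)/(n_{N+1-K}-n_K)$. Then, with an
absolute constant $C$,
\[
\Big\|\sum_{k=1}^Na_kz^{n_k}\Big\|_1\ge
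\frac4{\pi^2}\log N-C(1+\log\rho)\log\log N .
\]
\end{introE}

Thus the asymptotic form of the strong Littlewood conjecture holds whenever
$\log\rho=o(\log N/\log\log N)$. This covers all $N$-element subsets of
$[1,Ne^{\sqrt{\log N}}\,]$. We do not prove that conjecture for arbitrary sets.

The paper is arranged as follows. Section 2 collects the facts we need about
subdiagonal algebras and gives examples of chains. In Section 3 we construct
the cut-off and prove the determinant inequality. Section 4 contains the main
result and its corollaries. Section 5 is devoted to the strong Littlewood
conjecture.

\section{Subdiagonal algebras and chains of unitaries}

\subsection{Subdiagonal algebras}
Throughout, $\M$ is a von Neumann algebra with a faithful normal tracial state
$\tau$. We write $\|a\|_p=\tau(|a|^p)^{1/p}$ and
$\langle a,b\rangle=\tau(b^*a)$. The Fuglede-Kadison determinant of an
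invertible $a\in\M$ is $\Delta(a)=\exp\tau(\log|a|)$.

\begin{definition}
Let $H^\infty$ be a weak* closed unital subalgebra of $\M$, and let $\Phi$ be
the trace preserving conditional expectation onto
$\mathcal D=H^\infty\cap(H^\infty)^*$. We call $H^\infty$ a finite maximal
subdiagonal algebra if $H^\infty+(H^\infty)^*$ is weak* dense in $\M$ and
$\Phi$ is multiplicative on $H^\infty$. We put
$H_0^\infty=\{a\in H^\infty:\Phi(a)=0\}$.
\end{definition}

Maximality in the sense of \cite{Arv} follows from these conditions, by a
theorem of Exel \cite{Ex}. We will use two known results. On the circle they
are the existence of outer functions with prescribed modulus and Jensen's
inequality.

\begin{lemma}[{\cite[Theorem 4.2.1]{Arv}}]\label{fact}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$. Every
positive invertible $w\in\M$ can be written as $w=h^*h$ with
$h,h^{-1}\in H^\infty$.
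\end{lemma}

\begin{lemma}[\cite{La}]\label{jensen}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$. If
$h,h^{-1}\in H^\infty$, then $\Delta(\Phi(h))\le\Delta(h)$.
\end{lemma}

\subsection{Chains}

\begin{definition}
A sequence $u_1,u_2,\dots$ of unitaries in $\M$, finite or infinite, is a
chain for $H^\infty$ if $u_j^*u_k\in H_0^\infty$ whenever $j<k$.
\end{definition}

A chain is orthonormal in $L^2(\M,\tau)$, because $\tau$ vanishes on
$H_0^\infty$. It corresponds to a decreasing family
$u_1H^2\supseteq u_2H^2\supseteq\cdots$ of invariant subspaces of Beurling
type.

\begin{example}
Let $\M=L^\infty(\T,\mu)$, with the classical $H^\infty$. If $n_1<n_2<\cdots$
are integers, then $u_k=z^{n_k}$ is a chain. So is
$u_k=\theta_1\cdots\theta_k$, if the $\theta_j$ are inner functions that
vanish at the origin.
\end{example}

\begin{example}\label{exgroup}
Let $G$ be a discrete group with a total order that is invariant under left
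multiplication, and let $\M$ be its group von Neumann algebra with the
canonical trace. The weak* closed span of $\{\lambda(g):g\ge e\}$ is a finite
maximal subdiagonal algebra with $\mathcal D=\mathbb CI$. If
$g_1<g_2<\cdots$, then $g_j^{-1}g_k>e$ for $j<k$. Hence $u_k=\lambda(g_k)$ is
a chain.
\end{example}

\section{Analytic cut-offs and a determinant inequality}

\subsection{A factorization result}
The next proposition is a quantitative version of the cut-off used in the
density theorem of \cite{CHS}.

\begin{proposition}\label{cut}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, let
$f\in\M$, and let $t>0$. There is $\phi\in H^\infty$ such that
\begin{enumerate}
\item[(i)] $\|\phi\|_2^2+t^{-2}\|f\phi\|_2^2=1$;
\item[(ii)] $\tau(\phi)\ge\Delta(I+t^{-2}f^*f)^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w=I+t^{-2}f^*f$, and write $w=h^*h$ as in Lemma \ref{fact}. Since $\Phi$
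is multiplicative, $b=\Phi(h)$ is invertible in $\mathcal D$. After
multiplying $h$ on the left by a unitary of $\mathcal D$, we may assume that
$b$ is positive. Put $\phi=h^{-1}$. Then $\phi^*w\phi=I$, and taking the trace
gives (i). Moreover $\Phi(\phi)=b^{-1}$. The convexity of the exponential and
Lemma \ref{jensen} give
\[
\tau(\phi)=\tau(b^{-1})\ge\exp(-\tau(\log b))=\Delta(b)^{-1}
\ge\Delta(h)^{-1}=\Delta(w)^{-1/2}.\qedhere
\]
\end{proof}

\subsection{The determinant inequality}
Let $u_1,\dots,u_N$ be a chain and let $f=\sum_ka_ku_k$. Recall that
\[
T_f(x)^2=\frac1{1-x}\sum_{k=1}^N|a_k|^2x^k,\qquad 0<x<1 .
\]
If $f\ne0$, then $T_f$ is an increasing bijection of $(0,1)$ onto
$(0,\infty)$.

\begin{theorem}\label{det}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, let
$u_1,\dots,u_N$ be a chain, and let $f=\sum_ka_ku_k\ne0$. If $0<x<1$ and
$t=T_f(x)$, then
\[
\Delta(I+t^{-2}f^*f)\ge\frac1x .
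\]
\end{theorem}

\begin{proof}
Take $\phi$ from Proposition \ref{cut}, and put $c=\tau(\phi)>0$. By part (ii)
of that proposition, it is enough to prove that $c^2\le x$. Write
$\phi=cI+\psi$, so that $\psi\in H^\infty$ and $\tau(\psi)=0$. Part (i) becomes
\begin{equation}\label{budget}
\|\psi\|_2^2+t^{-2}\|f\phi\|_2^2=1-c^2 .
\end{equation}
Define
\[
\sigma=\sum_{k=1}^N|a_k|^2x^k=t^2(1-x),\qquad
y=\sum_{k=1}^Na_kx^ku_k,\qquad y_j=\sum_{k>j}a_kx^ku_k .
\]
Since the chain is orthonormal, $\langle f,y\rangle=\sigma$. Hence
\begin{equation}\label{split}
c\,\sigma=\langle f\phi,y\rangle-\langle f\psi,y\rangle .
\end{equation}

We claim that $\langle u_j\psi,u_k\rangle=\tau(u_k^*u_j\psi)$ vanishes for
$k\le j$. For $k=j$ it equals $\tau(\psi)$. For $k<j$ we have
$u_k^*u_j\psi\in H_0^\infty H^\infty\subseteq H_0^\infty$. This proves the
claim, and it follows that
\[
|\langle f\psi,y\rangle|=\Big|\sum_ja_j\langle u_j\psi,y_j\rangle\Big|
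\le B\,\|\psi\|_2,\qquad\text{where }B=\sum_j|a_j|\,\|y_j\|_2 .
\]
By the Cauchy-Schwarz inequality,
\begin{align*}
B^2&\le\sigma\sum_jx^{-j}\|y_j\|_2^2
=\sigma\sum_k|a_k|^2x^{2k}\sum_{j=1}^{k-1}x^{-j}\\
&=\sigma\sum_k|a_k|^2x^{2k}\,\frac{x^{1-k}-1}{1-x}
=t^2\big(x\sigma-\|y\|_2^2\big).
\end{align*}
In other words, $t^2\|y\|_2^2+B^2\le t^2x\sigma$. From (\ref{split}),
(\ref{budget}) and one more application of the Cauchy-Schwarz inequality, we
get
\[
c^2\sigma^2\le\big(t\|y\|_2\cdot t^{-1}\|f\phi\|_2+B\|\psi\|_2\big)^2
\le t^2x\sigma\,(1-c^2).
\]
Dividing by $t^2\sigma$ gives $c^2(1-x)\le x(1-c^2)$, that is, $c^2\le x$.
\end{proof}

\begin{example}\label{kernel}
Let $0\le r<1$ and let $f_r=(1-rz)^{-1}$ on $\T$, so that $u_k=z^{k-1}$ and
$a_k=r^{k-1}$ for all $k\ge1$. The equation $t=T_{f_r}(x)$ reads
$t^2(1-x)(1-r^2x)=x$. Expanding both sides, one checks that it implies
\[
|1-rz|^2+t^{-2}=x^{-1}|1-rxz|^2,\qquad z\in\T .
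\]
Both $\log|1-rz|$ and $\log|1-rxz|$ have mean zero. Therefore
$\Delta(1+t^{-2}|f_r|^2)=1/x$ for every $x$. Since the series for $f_r$
converges uniformly, Theorem \ref{det} is sharp.
\end{example}

\section{The generalized Hardy inequality}

\subsection{An $L^p$-inequality}
We now integrate Theorem \ref{det} in $t$.

\begin{lemma}\label{integrate}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, let
$u_1,\dots,u_N$ be a chain, and let $f=\sum_ka_ku_k$. Let
$\omega:(0,\infty)\to[0,\infty)$ be measurable, and put
$\Lambda(s)=\int_0^\infty\log(1+s^2/t^2)\,\omega(t)\,dt$. Then
\[
\tau(\Lambda(|f|))\ge\int_0^1\Big(\int_0^{T_f(x)}\omega(t)\,dt\Big)\frac{dx}x .
\]
\end{lemma}

\begin{proof}
We may assume that $f\ne0$. For every $t>0$, Theorem \ref{det} gives
\[
\tau\big(\log(I+t^{-2}|f|^2)\big)\ge-\log T_f^{-1}(t)
=\int_{\{x\,:\,T_f(x)>t\}}\frac{dx}x .
\]
Multiply by $\omega(t)$ and integrate. Tonelli's theorem, applied on the left
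with the spectral measure of $|f|$, finishes the proof.
\end{proof}

\begin{theorem}\label{Lp}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, let
$u_1,\dots,u_N$ be a chain, and let $f=\sum_ka_ku_k$. Then, for $0<p<2$,
\[
\|f\|_p^p\ge\frac{\sin(\pi p/2)}{\pi}\int_0^1T_f(x)^p\,\frac{dx}x .
\]
\end{theorem}

\begin{proof}
Take $\omega(t)=pt^{p-1}$ in Lemma \ref{integrate}. The inner integral on the
right is $T_f(x)^p$. Integration by parts and the substitution $t=sv$ give
\[
\Lambda(s)=2s^p\int_0^\infty\frac{v^{p-1}}{1+v^2}\,dv
=\frac{\pi}{\sin(\pi p/2)}\,s^p.\qedhere
\]
\end{proof}

For $p=1$, this way of recovering a trace norm from determinants is Coulson's
integral formula \cite{Co}. By Example \ref{kernel}, the two sides in Theorem
\ref{Lp} are equal for each $f_r$ and each $p$.

\subsection{Main result}

\begin{theorem}\label{main}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, and let
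$u_1,\dots,u_N$ be a chain. Then, for all $a_1,\dots,a_N\in\mathbb C$,
\[
\sum_{k=1}^N\frac{|a_k|}{k-\frac12}\le\pi\,\Big\|\sum_{k=1}^Na_ku_k\Big\|_1 .
\]
In particular, (\ref{GH}) holds with $C=\pi$, and with no smaller constant.
\end{theorem}

\begin{proof}
Let $f=\sum_ka_ku_k$. Since $\sum_{k\ge1}x^{k-1}=1/(1-x)$, the Cauchy-Schwarz
inequality gives $\sum_k|a_k|x^{k-1/2}\le T_f(x)$. By Theorem \ref{Lp} with
$p=1$,
\[
\pi\|f\|_1\ge\int_0^1T_f(x)\,\frac{dx}x
\ge\sum_{k=1}^N|a_k|\int_0^1x^{k-3/2}\,dx=\sum_{k=1}^N\frac{|a_k|}{k-\frac12}.
\]
That the constant cannot be lowered is classical. Indeed, as $r\to1$ we have
$\|f_r\|_1=\frac1\pi\log\frac1{1-r}+O(1)$, while
$\sum_kr^{k-1}/k\ge\log\frac1{1-r}$. So it suffices to test (\ref{GH}) on long
partial sums of $f_r$.
\end{proof}

By passing to Fej\'er means, one sees that the same inequality holds for every
$f\in L^1(\T,\mu)$ whose spectrum lies in an infinite sequence
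$n_1<n_2<\cdots$. We record two further consequences. The first is the dual
form of the theorem.

\begin{corollary}
Let $H^\infty$ be a finite maximal subdiagonal algebra in $(\M,\tau)$, and let
$u_1,u_2,\dots$ be a chain. If $|c_k|\le(k-\frac12)^{-1}$ for all $k$, then
there is $F\in\M$ such that $\|F\|\le\pi$ and $\tau(u_k^*F)=c_k$ for all $k$.
\end{corollary}

\begin{proof}
By Theorem \ref{main}, the functional
$\sum_ka_ku_k\mapsto\sum_ka_k\overline{c_k}$ has norm at most $\pi$ on the
linear span of the chain in $L^1(\M,\tau)$. The Hahn-Banach theorem extends it
to a functional $\langle\,\cdot\,,F\rangle$ with $F\in\M$ and $\|F\|\le\pi$.
\end{proof}

\begin{corollary}\label{groups}
Let $G$ be a left-orderable group with left regular representation $\lambda$.
If $g_1,\dots,g_N\in G$ are distinct and $|a_k|\ge1$ for all $k$, then
\[
\Big\|\sum_{k=1}^Na_k\lambda(g_k)\Big\|_1\ge\frac1\pi\log(2N+1).
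\]
In particular, (\ref{LC}) holds with $c=1/\pi$.
\end{corollary}

\begin{proof}
Relabel so that $g_1<\cdots<g_N$ in a left order of $G$. Apply Theorem
\ref{main} to the chain of Example \ref{exgroup}, and note that
$\sum_{k=1}^N(k-\frac12)^{-1}\ge\int_{1/2}^{N+1/2}ds/s=\log(2N+1)$.
\end{proof}

\section{The strong Littlewood conjecture}

In this section $\M=L^\infty(\T,\mu)$, and $C$ denotes absolute constants. We
fix
\[
f=\sum_{k=1}^Na_kz^{n_k},\qquad n_1<\cdots<n_N,\qquad|a_k|=1,
\]
and we put
\[
\ell=\log N,\qquad f_{[v]}=\sum_{k\le v}a_kz^{n_k},\qquad
\gamma_k=n_{N+1-k}-n_k .
\]
Theorem \ref{strong} is trivial, for a suitable $C$, if $\ell<3$ or
$\|f\|_1>\ell$. So we assume from now on that
\begin{equation}\label{standing}
\ell\ge3\qquad\text{and}\qquad\|f\|_1\le\ell .
\end{equation}

\subsection{A test function for one end of the spectrum}
As in \cite{CHS}, we first apply the Hahn-Banach theorem to a suitable
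unitarily invariant norm, and then correct the resulting functional by a
cut-off.

\begin{lemma}\label{test}
Assume (\ref{standing}), and let $1\le u\le v\le N$ be integers. There is
$F\in L^\infty(\T,\mu)$ such that
\begin{enumerate}
\item[(i)] $\widehat F(n)=0$ for all $n>n_v$;
\item[(ii)] $|F|\le1$, $|fF|\le2v\ell$ and $\|F\|_2\le u^{-1/2}$;
\item[(iii)] $\re\langle f,F\rangle\ge\frac1\pi\log\frac v{u\ell}-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $t_0=u\ell$ and $\beta=\log(v/t_0)-2$. If $\beta\le0$, we take $F=0$. So
let $\beta>0$. Define a norm on $L^1(\T,\mu)$ by
\[
\alpha(g)=\inf\{\|g_1\|_1+u^{-1/2}\|g_2\|_2:g=g_1+g_2\}.
\]
Let $\mathcal Q$ be the linear span of $\{z^n:n>n_v\}$. We claim that
$\alpha(g)\ge\beta/\pi$ for every $g\in f_{[v]}+\mathcal Q$.

The first $v$ coefficients of such a $g$ have modulus one. Hence, for $s>0$,
\[
T_g(e^{-s})\ge\frac{e^{-s/2}(1-e^{-vs})^{1/2}}{1-e^{-s}}
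\ge\frac{e^{-s/2}(1-e^{-vs})}{s}\ge\frac1s-\frac12-\frac{e^{-vs}}s .
\]
Apply Lemma \ref{integrate} with $\omega$ the indicator function of
$(t_0,\infty)$, and substitute $x=e^{-s}$. Since $1\le t_0<v$ and
$\int_1^\infty e^{-y}\,dy/y<\frac12$, we obtain
\begin{equation}\label{lower}
\int\Lambda(|g|)\,d\mu\ge\int_{1/v}^{1/t_0}\big(T_g(e^{-s})-t_0\big)\,ds
\ge\log\frac v{t_0}-2=\beta .
\end{equation}
For this $\omega$ we have $\Lambda'(s)=2\arctan(s/t_0)\in[0,\pi]$ and
$\Lambda(s)\le s^2/t_0$. If $g=g_1+g_2$, it follows that
$\Lambda(|g|)\le\pi|g_1|+|g_2|^2/t_0$. Put $\xi=u^{-1/2}\|g_2\|_2$. Then
(\ref{lower}) gives
\[
\beta\le\pi\|g_1\|_1+\xi^2/\ell .
\]
If $\xi\le\ell$, this shows that $\beta\le\pi(\|g_1\|_1+\xi)$. If $\xi>\ell$,
the same bound holds because $\beta\le\ell$. The claim is proved.

By the Hahn-Banach theorem, there is a linear functional of $\alpha$-norm at
most one that vanishes on $\mathcal Q$ and whose value at $f_{[v]}$ is real
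and at least $\beta/\pi$. Since $\alpha\le\|\cdot\|_1$ and
$\alpha\le u^{-1/2}\|\cdot\|_2$, it has the form
$\langle\,\cdot\,,F_0\rangle$ with $|F_0|\le1$ and $\|F_0\|_2\le u^{-1/2}$.

Let $\phi$ be the outer function with $|\phi|=\min(1,2v\ell/|f|)$ and
$\phi(0)>0$. By (\ref{standing}),
\[
\|1-\phi\|_2^2\le2(1-\phi(0))\le-2\log\phi(0)
=2\int\log^+\frac{|f|}{2v\ell}\,d\mu\le\frac1v .
\]
The function $F=\overline\phi F_0$ satisfies (i) and (ii). By (i),
\[
\re\langle f,F\rangle=\re\langle f_{[v]},F\rangle
\ge\frac\beta\pi-\|f_{[v]}\|_2\|1-\phi\|_2\ge\frac\beta\pi-1 ,
\]
which implies (iii).
\end{proof}

\subsection{Combining the two ends}
The extra factor $4/\pi$ comes from the Fourier series of the square wave. For
$|\zeta|,|\eta|<1$, let
\[
S(\zeta,\eta)=\frac2\pi\sum_{j=0}^\infty\frac{(-1)^j}{2j+1}
\big(\zeta^{j+1}\overline\eta^{\,j}+\eta^{j+1}\overline\zeta^{\,j}\big).
\]

\begin{lemma}\label{square}
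We have $|S(\zeta,\eta)|\le\min(1,|\zeta|+|\eta|)$.
\end{lemma}

\begin{proof}
If $\zeta=e^{i(a+b)}$ and $\eta=e^{i(a-b)}$, then
\[
\frac{\zeta+\eta}{|\zeta+\eta|}=e^{ia}\operatorname{sgn}(\cos b)
=\frac4\pi\,e^{ia}\sum_{j=0}^\infty\frac{(-1)^j}{2j+1}\cos(2j+1)b .
\]
Thus $S$ is the Poisson integral of a unimodular function on $\T^2$, and
$|S|\le1$. This also gives the second bound when $|\zeta|+|\eta|\ge1$.
Otherwise $|\zeta\eta|\le1/4$, and the series shows that
$|S|\le\frac2\pi\cdot\frac43\,(|\zeta|+|\eta|)$.
\end{proof}

\begin{proposition}\label{range}
Assume (\ref{standing}). Let $1\le u\le v\le N/2$ be integers such that
$\gamma_u<2\gamma_v$. Then
\[
\int_{\{u/\ell<|f|\le v\ell^2\}}|f|\,d\mu
\ge\frac4{\pi^2}\log\frac vu-C\log\ell .
\]
\end{proposition}

\begin{proof}
Take $F$ from Lemma \ref{test}. Apply the same lemma to $\overline f$ and
conjugate. This gives a function $G$ that satisfies (ii) and (iii), and has
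$\widehat G(n)=0$ for $n<n_{N+1-v}$. Put $r=1-1/\ell$ and $H=S(rF,rG)$. The
series for $H$ converges uniformly.

The hypothesis says that
\[
(n_v-n_u)+(n_{N+1-u}-n_{N+1-v})=\gamma_u-\gamma_v<\gamma_v .
\]
Let $j\ge1$. Every frequency of $F^{j+1}\overline G^{\,j}$ is at most
$n_v-j\gamma_v$, and hence is less than $n_u$. Therefore
\[
|\langle f,F^{j+1}\overline G^{\,j}\rangle|\le\|f_{[u]}\|_2\|F\|_2\le1 .
\]
Likewise, every frequency of $G^{j+1}\overline F^{\,j}$ exceeds $n_{N+1-u}$,
and so $|\langle f,G^{j+1}\overline F^{\,j}\rangle|\le1$. The terms with
$j\ge1$ thus contribute to $\langle f,H\rangle$ at most
\[
\frac4\pi\sum_{j\ge1}\frac{r^{2j+1}}{2j+1}
\le\frac2\pi\log\frac{1+r}{1-r}\le\log(2\ell)
\]
in modulus. By (iii), the term $j=0$ has real part at least
$\frac{4r}\pi\big(\frac1\pi\log\frac v{u\ell}-2\big)$. Since
$(1-r)\log(v/u)\le1$, we conclude that
\begin{equation}\label{pairing}
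\re\langle f,H\rangle\ge\frac4{\pi^2}\log\frac vu-C\log\ell .
\end{equation}

By Lemma \ref{square} and (ii), we have $|H|\le1$, $\|H\|_2\le2u^{-1/2}$ and
$|fH|\le4v\ell$. Together with (\ref{standing}), these give
\[
\int_{\{|f|\le u/\ell\}}|fH|\,d\mu
\le\Big(\frac u\ell\,\|f\|_1\Big)^{1/2}\|H\|_2\le2
\]
and
\[
\int_{\{|f|>v\ell^2\}}|fH|\,d\mu\le4v\ell\cdot\frac{\|f\|_1}{v\ell^2}\le4 .
\]
On the remaining set we use $|H|\le1$, and the result follows from
(\ref{pairing}).
\end{proof}

\subsection{The constant $4/\pi^2$}

\begin{theorem}\label{strong}
Let $N\ge3$, let $n_1<\cdots<n_N$ be integers, and let $|a_k|=1$ for all $k$.
Put $K=\lfloor N/3\rfloor$ and $\rho=(n_N-n_1)/(n_{N+1-K}-n_K)$. Then, with an
absolute constant $C$,
\[
\Big\|\sum_{k=1}^Na_kz^{n_k}\Big\|_1\ge
\frac4{\pi^2}\log N-C(1+\log\rho)\log\log N .
\]
\end{theorem}

\begin{proof}
We may assume (\ref{standing}). The numbers $\gamma_1,\dots,\gamma_K$ are
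positive and decreasing, and $\rho=\gamma_1/\gamma_K$. Choose integers
$1=p_1<\cdots<p_{m+1}=K+1$, with $m\le1+\log_2\rho$, such that
$\lfloor\log_2(\gamma_1/\gamma_k)\rfloor$ is constant on each block
$p_i\le k<p_{i+1}$. Then $\gamma_u<2\gamma_v$ whenever $u\le v$ lie in the
same block. We claim that, for $1\le i\le m$,
\begin{equation}\label{block}
\int_{\{p_i<|f|\le p_{i+1}\}}|f|\,d\mu
\ge\frac4{\pi^2}\log\frac{p_{i+1}}{p_i}-C\log\ell .
\end{equation}

If $p_{i+1}\le8\ell^3p_i$, the right side is negative for a suitable $C$.
Otherwise, put $u=\lceil p_i\ell\rceil$ and $v=\lfloor p_{i+1}/\ell^2\rfloor$.
Then
\[
p_i\le u\le v<p_{i+1},\qquad p_i\le u/\ell,\qquad v\ell^2\le p_{i+1},\qquad
\frac vu\ge\frac{p_{i+1}}{4\ell^3p_i},
\]
and (\ref{block}) follows from Proposition \ref{range}.

The sets in (\ref{block}) are pairwise disjoint. Summing over $i$ gives
$\|f\|_1\ge\frac4{\pi^2}\log(K+1)-Cm\log\ell$. Since $K+1\ge N/3$, the proof
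is complete.
\end{proof}

\begin{corollary}
Let $A$ range over $N$-element subsets of $\{1,\dots,L\}$, where $N\to\infty$
and $\log(L/N)=o(\log N/\log\log N)$. Then
\[
\Big\|\sum_{n\in A}z^n\Big\|_1\ge\Big(\frac4{\pi^2}-o(1)\Big)\log N ,
\]
and the constant $4/\pi^2$ is best possible.
\end{corollary}

\begin{proof}
We have $n_{N+1-K}-n_K\ge N/3$, so $\rho\le3L/N$, and Theorem \ref{strong}
applies. For $A=\{1,\dots,N\}$ the norm is a Lebesgue constant, which equals
$\frac4{\pi^2}\log N+O(1)$.
\end{proof}

\begin{remark}
For sets with no restriction on $\rho$, our results place the best asymptotic
constant in (\ref{LC}) between $1/\pi$ and $4/\pi^2$. By Theorem \ref{strong},
any family of sets with a constant below $4/\pi^2$ must satisfy
$\rho\ge N^{\delta/\log\log N}$ for some $\delta>0$. We have not been able to
rule out such families.
\end{remark}

\end{document}
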